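\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.15in]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{obs}{Observation}
\theoremstyle{definition}
\newtheorem{rmk}[lem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Pro}{\mathbb P}
\newcommand{\lm}{\lambda}
\newcommand{\si}{\sigma}
\newcommand{\ep}{\varepsilon}
\newcommand{\ac}{\rho_{\mathrm{ac}}}
\DeclareMathOperator{\var}{var}
\DeclareMathOperator{\supp}{supp}

\title[Gap probability for arbitrary spectral measures]
{The gap probability of a Gaussian stationary process with arbitrary spectral measure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We estimate the probability that a centered Gaussian stationary process is positive on $[0,N)$. Assuming only continuity, we show that capacity and ball probabilities determine it, up to a factor $2$ in the exponent and in the length of the interval. This yields necessary and sufficient conditions for the exponential bounds of Feldheim and Feldheim. It also gives the order of decay when the spectrum vanishes at the origin and has a regular tail, and the leading constant when that tail is light.
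\end{abstract}

\maketitle

\section{Introduction}

\subsection{Definitions}
Throughout, $f$ is a centered Gaussian stationary process (GSP) on $T=\Z$ or $T=\R$. It is not identically zero, and its paths are continuous if $T=\R$. No moment condition is imposed. The spectral measure $\rho$ lives on $T^*=[-\pi,\pi]$ or $T^*=\R$ respectively, and satisfies
\[
r(t):=\E[f(0)f(t)]=\int_{T^*}e^{-i\lm t}\,d\rho(\lm).
\]
We write $w$ for the density of its absolutely continuous part $\ac$. Time intervals are always intersected with $T$, and time integrals are sums if $T=\Z$. The letter $N$ denotes a positive integer. Constants $c,C>0$, and those implicit in $\asymp$, may depend on $\rho$ but not on $N$.

The \emph{gap probability} and the \emph{ball probability} of $f$ are
\[
H(N)=\Pro\big(f>0\text{ on }[0,N)\big),\qquad
B_N(\ep)=\Pro\Big(\sup_{[0,N)}|f|\le\ep\Big).
\]
Taking the infimum over probability measures $\nu$ on $[0,N)$, set
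\[
\si_N^2=\inf_\nu\var\Big(\int f\,d\nu\Big)=\inf_\nu\int|\widehat\nu|^2d\rho,
\qquad \tau_N=N\si_N^2 .
\]
The number $\si_N^{-2}$ is the \emph{capacity} of $[0,N)$. We call $\rho$ \emph{doubling} if $\rho([-2x,2x])\le C\rho([-x,x])$ for all $x>0$. In that case $\si_N^2\asymp\rho([-\frac1N,\frac1N])$ by Lemma~\ref{lem:cap}, so $\tau_N$ plays the role of the spectral density at the origin. Finally, let
\[
\Theta(N)=\inf_{\ep>0}\Big\{\frac{\ep^2}{2\si_N^2}-\log B_N(\ep)\Big\},
\]
with $\Theta(N)=\infty$ if $\si_N=0$. This is the cost of confining $f$ to $[-\ep,\ep]$ and then lifting it by at least $\ep$.

\subsection{Results}
Our main result says that this way of staying positive is essentially optimal for every process.

\begin{thm}[upper bound]\label{thm:up}
For every GSP and all positive integers $N,L$,
\[
H(N+L)\le\exp\Big(-\frac{\Theta(N)}{2\lceil N/L\rceil}\Big).
\]
\end{thm}

\begin{thm}[lower bound]\label{thm:low}
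For every GSP and all $N$, we have $H(N)\ge e^{-\Theta(N)}$.
\end{thm}

Together these give
\begin{equation}\label{eq:main}
H(2N)^2\le e^{-\Theta(N)}\le H(N).
\end{equation}
If $\rho$ is doubling, the change of length is immaterial and $-\log H(N)\asymp\Theta(N)$; see Section~\ref{sec:cap}.

The remaining theorems translate \eqref{eq:main} into spectral terms. We say that $H$ has an \emph{exponential upper bound} if $H(N)\le e^{-cN}$ for some $c>0$ and all large $N$. It has an \emph{exponential lower bound} if $H(N)\ge e^{-CN}$ for some $C$ and all large $N$.

\begin{thm}[exponential decay]\label{thm:exp}
Suppose that $\ac\ne0$.
\begin{enumerate}[\rm(a)]
\item $H$ has an exponential upper bound if and only if $\limsup_{x\to0}\rho([-x,x])/x<\infty$.
\item $H$ has an exponential lower bound if and only if $\liminf_{N\to\infty}\tau_N>0$.
\item $H$ has both if and only if $\rho([-x,x])\asymp x$ as $x\to0$.
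\end{enumerate}
\end{thm}

For singular measures both implications in (c) can fail (Section~\ref{sec:ex}), and the criterion involves a determinant. Let $\Sigma_N$ be the operator on $L^2[0,N)$ with kernel $r(t-s)$; on $\Z$ it is a Toeplitz matrix. Put
\[
D(N)=\log\det\big(1+\Sigma_N/\tau_N\big),
\]
with $D(N)=\infty$ if $\si_N=0$.

\begin{thm}[any spectral type]\label{thm:det}
Suppose that $T=\Z$ or that $\rho$ has compact support. Then
\[
\tfrac12D(N)\le\Theta(N)\le C\,D(N)\log\Big(2+\frac N{D(N)}\Big).
\]
Hence $H$ has an exponential upper bound if and only if $\liminf D(N)/N>0$, and an exponential lower bound if and only if $\limsup D(N)/N<\infty$.
\end{thm}

We say that $\rho$ has a \emph{regular tail} if, for some $R_0\ge\pi$, it is absolutely continuous on $\{|\lm|>R_0\}$ with $w(\lm)\asymp W(|\lm|)$ there, where $x^{1+\delta}W(x)$ is finite and non-increasing on $[R_0,\infty)$ for some $\delta\in(0,1]$. The choice $W=0$ covers $T=\Z$ and all compactly supported measures. Define
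\[
J(\tau)=\int_{T^*}\log\Big(1+\frac{w(\lm)}\tau\Big)d\lm,\qquad
\Psi(N)=N\,J(\tau_N)\log(2+\tau_N).
\]

\begin{thm}[order of decay]\label{thm:order}
If $\ac\neq0$ and $\rho$ has a regular tail, then $\Theta(N)\asymp\Psi(N)$.
\end{thm}

\begin{thm}[leading constant]\label{thm:sharp}
Suppose that $\ac\ne0$, that $w>0$ almost everywhere on $\supp\rho$, and that $\rho$ has a regular tail with $W(2x)=o(W(x))$ as $x\to\infty$ \textup($W=0$ is allowed\textup). If $\rho$ is doubling and $\kappa_N:=N\rho([-\frac1N,\frac1N])\to0$, then
\[
-\log H(N)=(1+o(1))\,\frac N{4\pi}\int_{T^*}\log\Big(1+\frac{w(\lm)}{\kappa_N}\Big)d\lm .
\]
\end{thm}

\begin{cor}\label{cor:ex}
Suppose that $\ac\ne0$ and $\rho([-x,x])\asymp x^{1+\alpha}$ as $x\to0$, where $\alpha>0$.
\begin{enumerate}[\rm(a)]
\item If $\supp\rho$ is compact, then $-\log H(N)\asymp N\log N$. If also $w>0$ a.e.\ on $\supp\rho$, then
\[
-\log H(N)\sim\frac{\alpha\,|\supp\rho|}{4\pi}\,N\log N .
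\]
\item If outside a compact set $\rho$ has a density comparable to $|\lm|^{-\beta}$, $\beta>1$, then $-\log H(N)\asymp N^{1+\alpha/\beta}$.
\item If $f$ is the derivative of the process with covariance $e^{-t^2/2}$, then $-\log H(N)\sim\frac4{3\pi}N(\log N)^{3/2}$.
\end{enumerate}
\end{cor}

As a check on (a), the increments of an i.i.d.\ sequence have $\alpha=2$ and $|\supp\rho|=2\pi$, and for them $H(N)=1/(N+1)!$.

\begin{rmk}\label{rmk:limit}
If $\rho([-x,x])/x$ has a limit in $(0,\infty]$ as $x\to0$, then $\frac1N\log H(N)$ converges. This was proved in \cite{FFMuk} under a logarithmic moment condition, which we remove in Section~\ref{sec:ext}.
\end{rmk}

\begin{rmk}
Theorems~\ref{thm:up} and~\ref{thm:low} have no hypotheses, but we do not evaluate $\Theta$ in every case. The bounds of Theorem~\ref{thm:det} differ by a logarithm when $D(N)=o(N)$. For measures on $\R$ with an irregular tail, our two-sided estimate in general remains in terms of $B_N$.
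\end{rmk}

\subsection{Overview}
Section~\ref{sec:disc} reviews earlier work and presents the inequality on which the paper rests. Theorems~\ref{thm:up} and~\ref{thm:low} are proved in Sections~\ref{sec:up} and~\ref{sec:low}. Section~\ref{sec:spec} estimates $\si_N$ and $B_N$. Theorems~\ref{thm:exp} and~\ref{thm:det} are proved in Section~\ref{sec:exp}, and Theorems~\ref{thm:order} and~\ref{thm:sharp} in Section~\ref{sec:rates}.

\section{Discussion}\label{sec:disc}

\subsection{Background}
Slepian \cite{Slep} asked how $H(N)$ decays and which features of the covariance are responsible. Extending work of Antezana, Buckley, Marzo and Olsen \cite{ABMO} on the cardinal sine, Feldheim and Feldheim \cite{FF} obtained both exponential bounds when $\rho$ has a finite positive moment and, near the origin, a density bounded above and below.

Feldheim, Feldheim and Nitzan \cite{FFN} treated measures with a finite positive moment, $\ac\ne0$ and $\rho([-x,x])\asymp x^{1+\alpha}$. They showed that $-\log H(N)$ has order $N^{1+\alpha}\log N$ for $-1<\alpha<0$ and order $N$ for $\alpha=0$. The latter is the sufficiency in Theorem~\ref{thm:exp}(c), under the moment condition. For $\alpha>0$ they showed that the order is at least $N\log N$, and exactly this on $\Z$. They expected the same for compactly supported measures on $\R$, and gave one-sided bounds for polynomial tails. Corollary~\ref{cor:ex} confirms their expectation, identifies the constant, and gives the order for polynomial tails. A spectral gap forces $H(N)\le e^{-cN^2}$ \cite{FFJNN}, which is sharp for compactly supported $\rho$ with $\ac\neq0$ \cite{KK,FFJNN}.

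Feldheim, Feldheim and Mukherjee \cite{FFMuk} proved that $-\frac1N\log H(N)$ converges when the density at the origin exists and is positive. They showed that, if $\ac\ne0$, the limit is positive exactly when that density is finite. They left open the conditions for positivity when $\ac=0$. Theorem~\ref{thm:det} supplies a criterion, at level zero, for sequences and for compactly supported spectra.

In the subexponential regime, Dembo and Mukherjee \cite{DM} found the order of decay for non-negative, regularly varying covariances. Feldheim, Feldheim and Muirhead \cite{FFMui} recently expressed the exact logarithmic asymptotics through capacity, in every dimension, under regularity assumptions. Where their theorem applies it is more precise than ours. Theorem~\ref{thm:sharp} is a counterpart in the superexponential regime.

The strategy behind Theorem~\ref{thm:low} is well known, and versions of it appear in \cite{FF,FFN,FFMui}. The new point is its converse, Theorem~\ref{thm:up}.

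\subsection{Standard tools}
We use the following facts; see \cite{AT,Lif}, and \cite{Roy} for (G3). Here $X$ is a centered Gaussian vector and $A,A'$ are closed symmetric convex sets. The finite-dimensional statements pass to continuous processes by approximation.
\begin{enumerate}[(G1)]
\item (Pr\'ekopa) If $K$ is convex, then $u\mapsto\Pro((u,X)\in K)$ is log-concave.
\item (Anderson) $\Pro(X+x\in A)\le\Pro(X\in A)$. Hence $\Pro(X\in A)$ does not increase when the covariance of $X$ increases as a quadratic form.
\item (Royen) $\Pro(X\in A\cap A')\ge\Pro(X\in A)\Pro(X\in A')$. In particular $B_N\ge B_L^{\lceil N/L\rceil}$.
\item (Cameron--Martin) If $\zeta$ is a linear functional of $f$ of variance $1$ and $h(t)=\E[f(t)\zeta]$, then $\Pro(f-sh\in A)\ge e^{-s^2/2}\Pro(f\in A)$.
\item (Fernique) $1-B_1(\ep)\le Ce^{-c\ep^2}$, and $B_1(\ep)>0$ for $\ep>0$. With (G3), this gives $-\log B_N(\ep)\le CNe^{-c\ep^2}$ for $\ep\ge1$.
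\item (Dudley) If $g$ is a GSP on $\R$ with spectral measure $\mu$, $R>0$ and $0<\beta\le2$, then
$\E\sup_{[0,1/R]}|g|\le C_\beta\big(\int(1+|\lm|/R)^\beta d\mu\big)^{1/2}$.
\end{enumerate}

\subsection{A key observation}
The next inequality compares a one-sided Gaussian event with a symmetric one. It is in the spirit of the Milman--Pajor inequality \cite{MP}, which compares a convex body with its symmetrization about the barycenter. For cones and Gaussian measure, no dimensional factor is lost.

\begin{obs}\label{obs:key}
Let $\xi$ be a standard Gaussian vector in $\R^d$ and let $a_1,\dots,a_n\in\R^d$. Set
\[
p=\Pro\big(\langle a_i,\xi\rangle>0\ \ \forall i\big),\qquad
b(u)=\Pro\big(|\langle a_i,\xi\rangle|\le\langle a_i,u\rangle\ \ \forall i\big).
\]
If $p>0$, there is $v\in\R^d$ such that $b(v)\ge\max\{p,\;p^2e^{|v|^2/2}\}$.
\end{obs}

\begin{proof}
Let $\gamma$ be the law of $\xi$ and $K=\{u:\langle a_i,u\rangle>0\ \forall i\}$. The function $b$ is positive on $K$, and log-concave by (G1). Let $\xi'$ be an independent copy of $\xi$. The vectors $(\xi\pm\xi')/\sqrt2$ are independent with law $\gamma$. They both lie in $K$ exactly when $|\langle a_i,\xi'\rangle|<\langle a_i,\xi\rangle$ for all $i$. Therefore
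\[
p^2=\int_Kb\,d\gamma .
\]
Let $v\in K$ be the barycenter of the probability measure $p^{-2}b\,d\gamma$ on $K$. For any $y\in\R^d$, the function $u\mapsto e^{\langle y,u\rangle}/b(u)$ is log-convex on $K$, hence convex. Jensen's inequality gives
\[
\frac{e^{\langle y,v\rangle}}{b(v)}\le\frac1{p^2}\int_Ke^{\langle y,u\rangle}d\gamma(u).
\]
For $y=0$ the right side equals $1/p$. For $y=v$ it is at most $p^{-2}e^{|v|^2/2}$. These are the two claimed bounds.
\end{proof}

\section{Upper bound: proof of Theorem~\ref{thm:up}}\label{sec:up}

Observation~\ref{obs:key} produces a barrier of unknown shape. We flatten it by averaging its translates, much as the process itself is averaged in the smoothing arguments of \cite{FFJNN,FFMuk}.

\begin{prop}\label{prop:flat}
Let $N,L$ be positive integers with $p=H(N+L)>0$. Then there is $s\ge0$ such that
\[
B_L(s\si_N)\ge\max\{p,\;p^2e^{s^2/2}\}.
\]
In particular, $B_L\big(2\si_N\sqrt{\log(1/p)}\big)\ge p$.
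\end{prop}

\begin{proof}
Let $\Gamma_j=T\cap2^{-j}\Z$. On the finite set $\Gamma_j\cap[0,N+L)$ represent the process as $f(t)=\langle a_t,\xi\rangle$. It is positive there with probability at least $p$. Take $v$ from Observation~\ref{obs:key} and put
\[
g(t)=\langle a_t,v\rangle,\qquad s_j=|v|,\qquad q_j=\max\{p,p^2e^{s_j^2/2}\}.
\]
Then $|f|\le g$ on $\Gamma_j\cap[0,N+L)$ with probability at least $q_j$. By stationarity, for each $x\in\Gamma_j\cap[0,N)$,
\begin{equation}\label{eq:shift}
\Pro\big(|f(t)|\le g(t+x)\ \ \forall t\in\Gamma_j\cap[0,L)\big)\ge q_j .
\end{equation}
Let $\nu$ minimize $\var(\int f\,d\nu)$ among probability measures on $\Gamma_j\cap[0,N)$, and call the minimum $\si_{N,j}^2$. By (G1), the probability in \eqref{eq:shift} is a log-concave function of the barrier. So \eqref{eq:shift} remains true with the barrier $\sum_x\nu(x)g(t+x)$. By Cauchy--Schwarz and stationarity,
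\[
\sum_x\nu(x)g(t+x)\le|v|\,\Big|\sum_x\nu(x)a_{t+x}\Big|=s_j\si_{N,j}.
\]
Thus $|f|\le s_j\si_{N,j}$ on $\Gamma_j\cap[0,L)$ with probability at least $q_j$.

As $q_j\le1$, we have $s_j\le2\sqrt{\log(1/p)}$, so $s_j\to s$ along a subsequence. Also $\si_{N,j}\to\si_N$, because $r$ is continuous. Hence, for every $i$ and every $\ep>s\si_N$,
\[
\Pro\Big(\max_{\Gamma_i\cap[0,L)}|f|\le\ep\Big)\ge\max\{p,p^2e^{s^2/2}\}.
\]
Let $i\to\infty$ and then $\ep\downarrow s\si_N$. The last assertion follows from the bound on $s_j$.
\end{proof}

To prove Theorem~\ref{thm:up} we may assume that $p=H(N+L)>0$. Take $s$ as above. Since $B_L(0)=0$, we have $s\si_N>0$. With $k=\lceil N/L\rceil$, (G3) gives
\[
\Theta(N)\le\frac{s^2}2-k\log B_L(s\si_N)\le k\Big(\frac{s^2}2-\log B_L(s\si_N)\Big)\le2k\log\frac1p .
\]
This is the required bound.\qed

\section{Lower bound: proof of Theorem~\ref{thm:low}}\label{sec:low}

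Assume that $\si_N>0$. We show that for all $u\ge0$ and $\ep>0$,
\begin{equation}\label{eq:level}
\Pro\big(f>u\text{ on }[0,N)\big)\ge e^{-(u+\ep)^2/2\si_N^2}B_N(\ep).
\end{equation}
The theorem is the case $u=0$.

By compactness, the infimum defining $\si_N^2$ is attained by a probability measure $\nu$ on the closure of $[0,N)\cap T$. Let $\zeta=\si_N^{-1}\int f\,d\nu$ and $h(t)=\E[f(t)\zeta]$. The variance associated with $(1-x)\nu+x\delta_t$, $0\le x\le 1$, is minimal at $x=0$. Differentiating there gives $h(t)\ge\si_N$ on $[0,N)$. So, for $s>(u+\ep)/\si_N$, the event $\{\sup_{[0,N)}|f-sh|\le\ep\}$ forces $f>u$ on $[0,N)$. By (G4) its probability is at least $e^{-s^2/2}B_N(\ep)$. Letting $s\downarrow(u+\ep)/\si_N$ proves \eqref{eq:level}.\qed

\section{Spectral estimates}\label{sec:spec}

\subsection{Capacity}\label{sec:cap}
Bounds like the first one below are familiar; compare \cite{FFMui}.

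\begin{lem}\label{lem:cap}
For all integers $1\le q\le N$,
\begin{equation}\label{eq:cap}
\tfrac34\,\rho\big([-\tfrac1N,\tfrac1N]\big)\le\si_N^2\le\int\min\Big\{1,\frac{2\pi q}{N|\lm|}\Big\}^{2q}d\rho(\lm).
\end{equation}
If $\rho$ is doubling, then $\si_N^2\asymp\rho([-\frac1N,\frac1N])\ge cN^{-C}$. If $\ac\ne0$, then $\si_N^2\ge e^{-CN}$.
\end{lem}

\begin{proof}
A probability measure $\nu$ on $[0,N)$ satisfies $|\widehat\nu(\lm)|\ge\cos\frac12$ for $|\lm|\le1/N$. This gives the left inequality. For the right one, take the $q$-fold convolution of the uniform measure on $[0,\lfloor N/q\rfloor)$. For doubling $\rho$, fix a large $q$ and sum over dyadic ranges of $N|\lm|$.

Now suppose that $w\ge c$ on a set $E$ of positive measure. The function $F(z)=\int e^{izt}d\nu(t)$ is bounded by $1$ in the upper half-plane, and $F(i)\ge e^{-N}$. With $d\omega=d\lm/(\pi(1+\lm^2))$, subharmonicity gives
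\[
-N\le\int_\R\log|F|\,d\omega\le\int_E\log|F|\,d\omega .
\]
By Jensen's inequality, $\int|F|^2d\rho\ge c\int_E|F|^2d\omega\ge c\,\omega(E)e^{-2N/\omega(E)}$.
\end{proof}

For doubling $\rho$, the lemma and (G3) give $\Theta(3N)\le C\Theta(N)$. Since $H$ and $\Theta$ are monotone, \eqref{eq:main} then yields $-\log H(N)\asymp\Theta(N)$.

\subsection{Ball probabilities}
Let $\Lambda_1\ge\Lambda_2\ge\dots$ be the eigenvalues of $\Sigma_N$. We need a classical inequality of Szeg\H o type.

\begin{obs}\label{obs:szego}
If $\Phi$ is concave and non-decreasing on $[0,\infty)$ with $\Phi(0)=0$, then
$\sum_j\Phi(\Lambda_j)\ge\frac N{2\pi}\int_{T^*}\Phi(2\pi w)\,d\lm$.
\end{obs}

\begin{proof}
Take an orthonormal basis of $L^2[0,N)$ consisting of eigenfunctions. If $e$ is one of them, its eigenvalue $\Lambda$ equals $\int|\widehat e|^2d\rho\ge\int|\widehat e|^2w\,d\lm$. As $\frac1{2\pi}|\widehat e|^2d\lm$ is a probability measure on $T^*$, Jensen's inequality gives $\Phi(\Lambda)\ge\frac1{2\pi}\int\Phi(2\pi w)|\widehat e|^2d\lm$. Sum over the basis and use Parseval's identity $\sum_e|\widehat e(\lm)|^2=N$.
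\end{proof}

For any $\tau>0$ we have $\E\exp(-\frac1{2\tau}\int_0^Nf^2)=\det(1+\Sigma_N/\tau)^{-1/2}$. Markov's inequality and Observation~\ref{obs:szego} therefore give
\begin{equation}\label{eq:ball}
\frac{N\ep^2}{2\tau}-\log B_N(\ep)\ge\frac12\log\det(1+\Sigma_N/\tau)\ge\frac N{4\pi}J(\tau).
\end{equation}
Taking $\tau=\tau_N$, we obtain for every GSP with $\si_N>0$
\begin{equation}\label{eq:ThetaD}
\Theta(N)\ge\frac12D(N)\ge\frac N{4\pi}J(\tau_N).
\end{equation}

\begin{lem}\label{lem:large}
If $\ac\ne0$, then $-\log B_N(\ep)\ge cNe^{-C\ep^2}$ for all $\ep>0$.
\end{lem}

\begin{proof}
By Observation~\ref{obs:szego}, $\sum_j\min\{\Lambda_j,1\}\ge2aN$ for some $a>0$ independent of $N$. Conditioning on $k\le aN$ values of $f$ changes $\Sigma_N$ by an operator of rank at most $k$. By the min-max principle, the conditional covariance operator has trace at least $\sum_{j>k}\Lambda_j\ge aN$. So some point of $[0,N)$ has conditional variance at least $a$.

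In this way we select, one after another, at least $aN$ points, each of variance at least $a$ given the previous ones. Successive conditioning and (G2) give $B_N(\ep)\le\Pro(\sqrt a\,|Z|\le\ep)^{aN}$, where $Z$ is standard Gaussian. The lemma follows.
\end{proof}

\begin{prop}\label{prop:Psi}
Suppose that $\ac\ne0$. Then $\Theta(N)\ge c\Psi(N)$ for all $N$. For each $\tau_0>0$ there is $C$ such that $\Theta(N)\le C\Psi(N)$ whenever $\tau_N\ge\tau_0$.
\end{prop}

\begin{proof}
Write $\tau=\tau_N$. If $\tau\ge\tau_0$, then $\frac{\tau_0}\tau J(\tau_0)\le J(\tau)\le\frac1\tau\int w$, so $\Psi(N)\asymp\frac N\tau\log(2+\tau)$. For the upper bound, take $\ep^2$ to be a large multiple of $\log(2+\tau)$ in the definition of $\Theta$ and use (G5).

For $\tau\le1$ the lower bound follows from \eqref{eq:ThetaD}. For $\tau\ge1$, Lemma~\ref{lem:large} gives
\[
\Theta(N)\ge N\inf_{\ep>0}\Big\{\frac{\ep^2}{2\tau}+ce^{-C\ep^2}\Big\}.
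\]
If $C\ep^2\ge\frac12\log(2+\tau)$, the first term is at least $c'\log(2+\tau)/\tau$. Otherwise the second term is at least $c(2+\tau)^{-1/2}\ge c'\log(2+\tau)/\tau$.
\end{proof}

\section{Exponential decay: proofs of Theorems~\ref{thm:exp} and~\ref{thm:det}}\label{sec:exp}

By \eqref{eq:main} and monotonicity, $H$ has an exponential upper bound if and only if $\liminf\Theta(N)/N>0$. It has an exponential lower bound if and only if $\limsup\Theta(N)/N<\infty$.

\subsection{Proof of Theorem~\ref{thm:exp}}
The function $J(\tau)\log(2+\tau)$ is positive and continuous on $(0,\infty)$. It tends to $\infty$ at $0$ and to $0$ at $\infty$. By Proposition~\ref{prop:Psi}, the upper bound holds exactly when $\tau_N$ is bounded, and the lower bound holds exactly when $\tau_N$ is bounded away from zero. This proves (b).

If $\tau_N$ is bounded, then $\rho([-x,x])\le Cx$ for all $x>0$ by \eqref{eq:cap}. Conversely, suppose that $\rho([-x,x])\le Cx$ for small $x$, and hence for all $x$ with a larger constant. Taking $q=1$ in \eqref{eq:cap} and summing dyadically, we get for every $K\ge1$
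\begin{equation}\label{eq:K}
\tau_N\le N\rho\big([-\tfrac KN,\tfrac KN]\big)+\frac{C'}K ,
\end{equation}
with $C'$ independent of $K$. So $\tau_N$ is bounded, which proves (a).

If both exponential bounds hold, then $\tau_N\ge c$, and \eqref{eq:K} with a large fixed $K$ gives $\rho([-x,x])\ge c'x$ for small $x$. Conversely, this last inequality implies $\liminf\tau_N>0$ by \eqref{eq:cap}. This proves (c).\qed

\subsection{Proof of Theorem~\ref{thm:det}}
In view of \eqref{eq:ThetaD}, only the upper bound on $\Theta$ needs proof. We may assume that $N\ge2$ and $\si_N>0$. Write $\si,\tau,D$ for $\si_N,\tau_N,D(N)$, and put
\[
v=\si^2D,\qquad R=1+D/N .
\]
Since $e^D\ge1+\operatorname{tr}\Sigma_N/\tau=1+r(0)/\si^2\ge2$, we have
\begin{equation}\label{eq:rv}
\log\big(r(0)/v\big)\le D+1\le NR .
\end{equation}

For an interval $I$, let $\Pro_I$ have density proportional to $\exp(-\frac1{2\tau}\int_If^2)$ with respect to $\Pro$. Under $\Pro_I$ the process is centered Gaussian. Enlarging $I$ adds a non-negative quadratic form to the inverse covariance, so it can only decrease the variance of a linear functional. Under $\Pro_{[0,N)}$,
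\[
\int_0^N\var f(t)\,dt=\sum_j\frac{\Lambda_j}{1+\Lambda_j/\tau}\le\tau D=Nv ,
\]
so some point of $[0,N)$ has variance at most $v$. Let $Q=\Pro_{[-2N,3N)}$. Translating the window $[0,N)$, we find that
\begin{equation}\label{eq:Qvar}
\var_Qf(t)\le v\qquad\text{for all }t\in[-N,2N).
\end{equation}
Fischer's inequality for block determinants gives $\det(1+\Sigma_{5N}/\tau)\le e^{5D}$. Hence $\Pro(A)\ge e^{-5D/2}Q(A)$ for every event $A$.

We claim that $[0,N)$ is a union of at most $2NR$ sets $I$ satisfying
\begin{equation}\label{eq:blocks}
Q\Big(\sup_I|f|>Cu\sqrt v\Big)\le2e^{-u^2}\qquad\text{for all }u>0.
\end{equation}
On $\Z$, take single points and use \eqref{eq:Qvar}.

On $\R$, let $\supp\rho\subset[-a,a]$. Then $f$ is entire and $\E_Q|f(z)|^2\le\E|f(z)|^2\le r(0)e^{2a|\operatorname{Im}z|}$. Let $\zeta$ be a linear functional of $Q$-variance $1$. The entire function $h(z)=\E_Q[f(z)\zeta]$ is bounded by $\sqrt{r(0)}\,e^{a|\operatorname{Im}z|}$ everywhere, and by $\sqrt v$ on $[-N,2N]$. Let $t\in[0,N]$ and $|z-t|\le1/R$. In the half-plane containing $z$, the harmonic measure of $\R\setminus[-N,2N]$ at $z$ is at most $C/(NR)$. The two-constants theorem for $h(z)e^{\pm iaz}$ and \eqref{eq:rv} give $|h(z)|\le C\sqrt v$. By Cauchy's estimate, $|h'(t)|\le CR\sqrt v$. As $\zeta$ is arbitrary, $\var_Qf'(t)\le CR^2v$.

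Now divide $[0,N)$ into $\lceil NR\rceil$ equal intervals. On such an interval $I$, with left endpoint $t$, we have $\sup_I|f|\le|f(t)|+\int_I|f'|$. Jensen's inequality gives $\E_Q\exp(\sup_I|f|^2/(C^2v))\le2$ for large $C$, and \eqref{eq:blocks} follows.

Choose $u^2=\log(4+4NR/D)=\log(8+4N/D)$, so that $2e^{-u^2}\le\min\{\frac12,\frac D{2NR}\}$. By (G3) and \eqref{eq:blocks}, $Q(\sup_{[0,N)}|f|\le Cu\sqrt v)\ge e^{-2D}$. Taking $\ep=Cu\sqrt v$ in the definition of $\Theta$ yields
\[
\Theta(N)\le\tfrac12C^2u^2D+\tfrac92D\le C'D\log(2+N/D).
\]
The two criteria follow, since $x\log(2+1/x)$ increases from $0$ to $\infty$ on $(0,\infty)$.\qed

\subsection{Two singular examples}\label{sec:ex}
Let $T=\Z$. We use that $A\mapsto\log\det(1+A)$ is monotone, subadditive and at most $\operatorname{tr}A$ on non-negative matrices. Both measures below are doubling.

First let $\rho=\sum_{j\ge1}2^{-j}(\delta_{2^{-j}}+\delta_{-2^{-j}})$. Then $\rho([-x,x])\asymp x$ and $\tau_N\asymp1$. Each pair of atoms contributes a matrix of rank at most two to $\Sigma_N$, so $D(N)\le2\sum_j\log(1+CN2^{-j})=O(\log^2N)$. Thus $-\log H(N)=O(\log^3N)$.

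Next let $\rho=\sum_{j\ge2}\rho_j$, where $\rho_j$ gives mass $4^{-j}$ to each point $2\pi k/2^j$ with $k$ odd and $|k|<2^{j-1}$. Then $\rho([-x,x])\asymp x^2$ and $\tau_N\asymp1/N$. Take $N=2^n$. For $j\le n$, the matrix contributed by $\rho_j$ has $2^{j-1}$ non-zero eigenvalues, all equal to $N4^{-j}$. The terms with $j>n$ have total trace at most $1$. Hence
\[
cN\le D(N)\le C\sum_{j\le n}2^j(1+n-j)+CN\le C'N .
\]
So $-\log H(N)\asymp N$, although $\rho$ is purely atomic and its density at the origin is zero.

\subsection{Extension: proof of Remark~\ref{rmk:limit}}\label{sec:ext}
We use \cite[Theorem~1]{FFMuk}, which states the following. Suppose that $\rho([-x,x])/x$ has a limit in $(0,\infty]$ and $\int\log^{1+\beta}(2+|\lm|)\,d\rho<\infty$ for some $\beta>0$. Then $-\frac1N\log\Pro(f>u\text{ on }[0,N))$ has a finite limit for every $u\in\R$. This covers $T=\Z$, so let $T=\R$.

For $0<a\le1$ put $f_a(t)=\frac1a\int_0^af(t+s)\,ds$. Its spectral measure is $|k_a|^2\rho$, where $k_a(\lm)=\frac1a\int_0^ae^{-i\lm s}ds$. The quoted theorem applies to $f_a$; call the limit $\varphi_a(u)$. Since $f>u$ on $[0,N+1)$ implies $f_a>u$ on $[0,N)$, we have
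\[
0\le\varphi_a(0)\le\liminf_{N\to\infty}-\tfrac1N\log H(N),\qquad\varphi_a(1)\le C .
\]
The last bound comes from \eqref{eq:level}, \eqref{eq:cap} and (G5), and does not depend on $a$. By (G1), $\varphi_a$ is convex. So $\varphi_a(\ep)\le\varphi_a(0)+C\ep$ for $0<\ep<1$.

In law, $f$ is the sum of $f_a$ and an independent GSP with spectral measure $(1-|k_a|^2)\rho$. Now $1-|k_a|^2\le C_0^2|1-k_a|^2$ with an absolute constant, and $|1-k_a|^2\rho$ is the spectral measure of $f-f_a$. By (G2) and (G3),
\[
\limsup_{N\to\infty}-\tfrac1N\log H(N)\le\varphi_a(\ep)-\log\Pro\Big(\sup_{[0,1]}|f-f_a|\le\ep/C_0\Big).
\]
The last term tends to $0$ as $a\to0$, because $f$ is continuous. So the upper and lower limits differ by at most $C\ep$, and $\ep$ is arbitrary.\qed

\section{Rates of decay: proofs of Theorems~\ref{thm:order} and~\ref{thm:sharp}}\label{sec:rates}

In this section $\ac\ne0$ and $\rho$ has a regular tail. If $T=\Z$, we view $\rho$ as a measure on $\R$. Enlarging $R_0$, we may assume that $S=\supp\rho\cap[-R_0,R_0]$ has positive Lebesgue measure. For $\tau>0$, let $R(\tau)$ be the smallest number $R=2^jR_0$, $j\ge0$, such that $W(R)\le\tau$. Then
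\begin{equation}\label{eq:tail}
W(x)\le\tau\,\big(R(\tau)/x\big)^{1+\delta}\qquad\text{for }x\ge R(\tau).
\end{equation}

\subsection{Comparison with a periodic process}

\begin{prop}\label{prop:per}
Fix $\theta\in(0,1]$, and suppose that $\tau=\tau_N\le1$. Put $m=1+\lceil\log\si_N^{-2}\rceil$ and $\eta=11m/(\theta N)$, and let $S'$ be the closed $2\eta$-neighborhood of $S$. Then
\begin{multline*}
\Theta(N)\le\frac{(1+2\theta)N}{4\pi}\Big[(|S'|+8\eta)\log\Big(1+\frac C\tau\Big)+\int_{|\lm|>R_0}\log\Big(1+\frac{Cw}\tau\Big)d\lm\Big]\\
+CNR(\tau),
\end{multline*}
where $C$ depends only on $\rho$ and $\theta$.
\end{prop}

\begin{proof}
Write $\si=\si_N$, $R=R(\tau)$, $L=\theta N$, $M=N+2L$ and $\lm_k=2\pi k/M$ for $k\in\Z$. Note that $2\pi/M\le\eta\le C$, by Lemma~\ref{lem:cap}.

\smallskip
\emph{Step 1: domination.} Let $\chi$ be the convolution of the indicator of $[-L/2,N+L/2]$ with $m+1$ centered uniform densities, one of width $L/2$ and the others of width $L/(2m)$. Then $\chi=1$ on $[0,N]$, and $\chi=0$ outside $[-L,N+L]$. Expanding $\chi(t)e^{i\lm t}$ in a Fourier series on the latter interval gives
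\[
e^{i\lm t}=\sum_kc_k(\lm)e^{i\lm_kt}\quad(0\le t\le N),\qquad c_k(\lm)=\frac{\widehat\chi(\lm_k-\lm)}M .
\]
The Fourier transform of a uniform density of width $d$ is bounded by $\min\{1,2/(d|\xi|)\}$. Since $\eta\ge4em/L$, it follows that
\begin{equation}\label{eq:ck}
|c_k(\lm)|\le\frac C{1+M^2(\lm-\lm_k)^2}\times
\begin{cases}1,&|\lm-\lm_k|\le\eta,\\ e^{-m},&|\lm-\lm_k|>\eta.\end{cases}
\end{equation}
In particular $A=\sup_\lm\sum_k|c_k(\lm)|\le C$. Set $b_k=A\int|c_k|\,d\rho=b_{-k}$. Let $g$ be the periodic GSP on $\R$ with spectral measure $\sum_kb_k\delta_{\lm_k}$. For a finite sum $P(\lm)=\sum_jx_je^{i\lm t_j}$ with $t_j\in[0,N]$, Cauchy--Schwarz gives
\[
|P(\lm)|^2\le A\sum_k|c_k(\lm)|\,|P(\lm_k)|^2 .
\]
Integrating against $\rho$ shows that the covariance of $g$ dominates that of $f$ on $[0,N)$. By (G2), $B_N(\ep)\ge\Pro(\sup_{[0,N]}|g|\le\ep)$.

\smallskip
\emph{Step 2: the size of $b_k$.} Write $b_k=b_k^{(1)}+b_k^{(2)}+b_k^{(3)}$, splitting the integral over the three regions
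\[
\{|\lm-\lm_k|\le\eta,\ |\lm|\le R_0\},\qquad\{|\lm-\lm_k|\le\eta,\ |\lm|>R_0\},\qquad\{|\lm-\lm_k|>\eta\}.
\]
Using \eqref{eq:ck}, we obtain the following.
\begin{enumerate}[(i)]
\item $\sum_kb_k^{(1)}\le C$, and $b_k^{(1)}=0$ unless $\lm_k$ is within distance $\eta$ of $S$.
\item $b_k^{(2)}\le\frac CNW(\max\{R_0,|\lm_k|-\eta\})$, and $b_k^{(2)}=0$ if $|\lm_k|<R_0-\eta$.
\item $\sum_kb_k^{(3)}(1+|\lm_k|)^{\delta/2}\le Ce^{-m}\int(1+|\lm|)^{\delta/2}d\rho\le C\si^2$.
\end{enumerate}
For (iii) we used $1+|\lm_k|\le(1+|\lm|)(1+|\lm-\lm_k|)$ and $\delta/2<1$. These bounds show in particular that $g$ is continuous.

\smallskip
\emph{Step 3: lowering the variances.} The process $g$ is a Fourier series with independent real Gaussian coefficients, one for each $k\in\Z$. Let $\tilde g$ be obtained by replacing $b_k$ with $\min\{b_k,\si^2\}$; this changes finitely many coefficients. For $y\le x$, the density of $\mathcal N(0,x)$ is at least $\sqrt{y/x}$ times that of $\mathcal N(0,y)$. Therefore
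\[
\Pro\Big(\sup_{[0,N]}|g|\le\ep\Big)\ge\prod_k\big(1+b_k/\si^2\big)^{-1/2}\;\Pro\Big(\sup_{[0,N]}|\tilde g|\le\ep\Big).
\]
There are at most $CNR$ indices with $|\lm_k|<2(R+\eta)$. For all others, $b_k^{(1)}=0$, and $b_k^{(2)}\le C\si^2(R/|\lm_k|)^{1+\delta}$ by (ii) and \eqref{eq:tail}. Together with (iii), this gives
\[
\sum_k\min\{b_k,\si^2\}\,(1+|\lm_k|/R)^{\delta/2}\le CNR\si^2 .
\]
By (G6) and Markov's inequality, $\Pro(\sup_{[0,1/R]}|\tilde g|\le\ep)\ge\frac12$ for $\ep^2=C'NR\si^2$. By (G3), $\Pro(\sup_{[0,N]}|\tilde g|\le\ep)\ge2^{-\lceil NR\rceil}$. Using this $\ep$ in the definition of $\Theta$, we get
\[
\Theta(N)\le\frac12\sum_{i=1}^3\sum_k\log\big(1+b_k^{(i)}/\si^2\big)+CNR .
\]

\smallskip
\emph{Step 4: summation.} The sum for $i=3$ is bounded, by (iii). The sum for $i=1$ has at most $n=\frac M{2\pi}|S'|$ non-zero terms, and $n\ge cN$. By concavity it is at most
\[
n\log\big(1+C/(n\si^2)\big)\le n\log(1+C'/\tau).
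\]
For $i=2$, there are at most $\frac M{2\pi}\cdot8\eta$ indices with $R_0-\eta\le|\lm_k|<R_0+2\eta$, and each contributes at most $\log(1+C/\tau)$. Since $W$ is non-increasing, the indices with $|\lm_k|\ge R_0+2\eta$ contribute at most $\frac M{2\pi}\int_{|\lm|>R_0}\log(1+Cw/\tau)\,d\lm$. Adding these bounds proves the proposition.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:order}}
By Proposition~\ref{prop:Psi}, it remains to show that $\Theta(N)\le CNJ(\tau)$ when $\tau=\tau_N\le1$. Apply Proposition~\ref{prop:per} with $\theta=1$. Since $\ac\ne0$, we have $\log(1+C/\tau)\le C'J(\tau)$. Since $\eta\le C$, the bracket is at most $CJ(\tau)$. Finally, $R=R(\tau)\le CJ(\tau)$. Indeed, if $R\ge4R_0$ then $W>\tau$ on $[R/4,R/2]$, and otherwise $R\le CJ(1)$.\qed

\subsection{Proof of Theorem~\ref{thm:sharp}}
We first check that
\begin{equation}\label{eq:slow}
R(\tau)=o(J(\tau))\quad\text{and}\quad J(\tau/K)\sim J(\tau)\qquad\text{as }\tau\to0,
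\end{equation}
for each fixed $K\ge1$. If $R=R(\tau)$ stays bounded, the first claim holds because $J(\tau)\to\infty$. Otherwise $R\to\infty$ and $W(R/2)>\tau$. On $[R/8,R/4]$ we then have $W/\tau\ge W(R/4)/W(R/2)\to\infty$, so $J(\tau)/R\to\infty$. For the second claim, \eqref{eq:tail} gives
\[
0\le J(\tau/K)-J(\tau)\le\int\min\{\log K,\,Kw/\tau\}\,d\lm\le C_KR(\tau).
\]

Fix $\theta\in(0,\frac12)$. By Lemma~\ref{lem:cap}, $\tau=\tau_N\asymp\kappa_N\to0$ and $m=O(\log N)$. So in Proposition~\ref{prop:per} we have $\eta\to0$, and $|S'|\to|S|$ because $S$ is compact. As $w>0$ a.e.\ on $S$, Fatou's lemma gives
\[
|S|\log(1+C/\tau)\le(1+o(1))\int_S\log(1+Cw/\tau)\,d\lm .
\]
The bracket in Proposition~\ref{prop:per} is thus at most $(1+o(1))J(\tau/C)$. Write $\ell=-\log H(N)$. By Theorem~\ref{thm:low} and \eqref{eq:slow},
\[
\ell\le(1+2\theta+o(1))\frac N{4\pi}J(\kappa_N).
\]

For the opposite bound let $L=\lceil\theta N\rceil$. Proposition~\ref{prop:flat}, applied to the pair $(L,N-L)$, gives $B_{N-L}(2\si_L\sqrt\ell)\ge e^{-\ell}$. Insert this in \eqref{eq:ball}, with length $N-L$ and parameter $\tau'=N\si_L^2/\theta$, to get
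\[
(1+2\theta)\,\ell\ge\frac{N-L}{4\pi}J(\tau').
\]
By doubling, $\tau'\asymp\kappa_N$, so $J(\tau')\sim J(\kappa_N)$ by \eqref{eq:slow}. Letting $N\to\infty$ and then $\theta\to0$ completes the proof.\qed

\subsection{Proof of Corollary~\ref{cor:ex}}
The measure is doubling and $\tau_N\asymp\kappa_N\asymp N^{-\alpha}$. We apply Theorems~\ref{thm:order} and~\ref{thm:sharp}, so it suffices to evaluate $J(\tau)$ as $\tau\to0$. In case (a), Jensen's inequality and Fatou's lemma give $J(\tau)\sim|\{w>0\}|\log(1/\tau)$. In case (b), $J(\tau)\asymp\tau^{-1/\beta}$. In case (c), $w(\lm)=\lm^2e^{-\lm^2/2}/\sqrt{2\pi}$ and $\alpha=2$, so
\[
J(\kappa_N)\sim\int_\R\big(2\log N-\lm^2/2\big)_+\,d\lm=\tfrac{16}3(\log N)^{3/2}.
\]
This gives the stated asymptotics.\qed

\begin{thebibliography}{99}

\bibitem{AT} R.~J. Adler and J.~E. Taylor, \emph{Random Fields and Geometry}, Springer, 2007.

\bibitem{ABMO} J. Antezana, J. Buckley, J. Marzo and J.-F. Olsen, \emph{Gap probabilities for the cardinal sine}, J. Math. Anal. Appl. 396 (2012).

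\bibitem{DM} A. Dembo and S. Mukherjee, \emph{Persistence of Gaussian processes: non-summable correlations}, Probab. Theory Related Fields 169 (2017); arXiv:1508.06659.

\bibitem{FF} N.~D. Feldheim and O.~N. Feldheim, \emph{Long gaps between sign-changes of Gaussian stationary processes}, Int. Math. Res. Not. (2015); arXiv:1307.0119.

\bibitem{FFJNN} N. Feldheim, O. Feldheim, B. Jaye, F. Nazarov and S. Nitzan, \emph{On the probability that a stationary Gaussian process with spectral gap remains non-negative on a long interval}, Int. Math. Res. Not. (2020); arXiv:1801.10392.

\bibitem{FFMui} N. Feldheim, O. Feldheim and S. Muirhead, \emph{Persistence and entropic repulsion of stationary Gaussian fields with spectral singularity at the origin}, arXiv:2605.20587.

\bibitem{FFMuk} N. Feldheim, O. Feldheim and S. Mukherjee, \emph{Persistence and ball exponents for Gaussian stationary processes}, Comm. Pure Appl. Math. (2025); arXiv:2112.04820.

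\bibitem{FFN} N. Feldheim, O. Feldheim and S. Nitzan, \emph{Persistence of Gaussian stationary processes: a spectral perspective}, Ann. Probab. 49 (2021), 1067--1096.

\bibitem{KK} M. Krishna and M. Krishnapur, \emph{Persistence probabilities in centered, stationary, Gaussian processes in discrete time}, Indian J. Pure Appl. Math. 47 (2016), 183--194.

\bibitem{Lif} M.~A. Lifshits, \emph{Gaussian Random Functions}, Kluwer, 1995.

\bibitem{MP} V.~D. Milman and A. Pajor, \emph{Entropy and asymptotic geometry of non-symmetric convex bodies}, Adv. Math. 152 (2000), 314--335.

\bibitem{Roy} T. Royen, \emph{A simple proof of the Gaussian correlation conjecture extended to some multivariate gamma distributions}, Far East J. Theor. Stat. 48 (2014), 139--145.

\bibitem{Slep} D. Slepian, \emph{The one-sided barrier problem for Gaussian noise}, Bell System Tech. J. 41 (1962), 463--501.

\end{thebibliography}

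\end{document}
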